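\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\TT{\mathbb{T}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\kk{\Bbbk}
\newcommand\Alt{\operatorname{Alt}}
\newcommand\Fix{\operatorname{Fix}}
\newcommand\Prob{\operatorname{Prob}}
\newcommand\eps{\varepsilon}
\newcommand\tP{\widetilde{P}}
\newcommand\tW{\widetilde{W}}
\newcommand\tC{\widetilde{C}}
\newcommand\tG{\widetilde{\Gamma}}
\newcommand\tY{\widetilde{Y}}
\newcommand\tpsi{\widetilde{\psi}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\title[Finitely presented groups and $C^*$-simplicity]{Finitely presented groups with unique
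trace and non-simple reduced $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that there are non-amenable, finitely presented, simple groups whose reduced
$C^*$-algebras are not simple. So even among finitely presented groups, $C^*$-simplicity
does not follow from triviality of the amenable radical, or from uniqueness of the trace. Our
examples are of type $F_3$. We also show that an arbitrary discrete group is $C^*$-simple if
and only if its group algebra acts faithfully on the permutation module of each amenable
subgroup.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete group. It is called \emph{$C^*$-simple} if its reduced
$C^*$-algebra $C^*_r(\Gamma)$ is simple. A nontrivial amenable normal subgroup rules this out,
and it was long an open problem whether there is any other obstruction (see \cite{dlH}).
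Kalantar and Kennedy characterised $C^*$-simplicity in terms of boundary actions \cite{KK}.
Breuillard, Kalantar, Kennedy and Ozawa then showed that the absence of nontrivial amenable
normal subgroups is equivalent to uniqueness of the trace on $C^*_r(\Gamma)$ \cite{BKKO}. The two
properties were separated by Le Boudec \cite{LB}, using groups acting on trees, some of them
finitely generated and simple. Further examples appear in \cite{BIO, IO}.

As far as we know, none of these examples is finitely presented, and the problem has remained
open for finitely presented groups. Thompson's group $T$ is an example exactly if Thompson's
group $F$ is amenable \cite{HO, LBMB}. The infinite finitely presented simple group announced
in \cite{OAI} is amenable, so it fails to be $C^*$-simple for the classical reason. We settle
the finitely presented case: there are infinitely many finitely presented groups that are
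simple and non-amenable but not $C^*$-simple. They even have classifying spaces with finite
$3$-skeleta (see Theorem~\ref{thm:main} and Corollary~\ref{cor:main}).

Our starting point is the way Brown, Clark, Farthing and Sims produce ideals in groupoid
algebras \cite{BCFS}. They represent the algebra on the orbit of a unit. This representation
cannot see isotropy, so it annihilates $1_{s(B)} - 1_B$ whenever $B$ is a compact open
bisection consisting of isotropy. For a group action, the orbit representation is continuous
for the reduced norm if the stabiliser is amenable, and two such bisections can sometimes be
combined into an element $(1-g)(1-g')$ of the group ring. Elements of this form were used by
Haagerup and Olesen \cite{HO}, and the conditions on a tree action that make them available are
those of \cite[Theorem~A]{LB}. One needs amenable stabilisers, and each half-tree must support
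a nontrivial element.

The difficulty is that elements supported on disjoint half-trees commute, however far apart
the half-trees are. This suggests infinitely many independent relations. We avoid them by
arranging that the elements supported on a half-tree form a \emph{finitely generated} amenable
group $P$. Then finitely many commutators, taken across a single edge, account for all of
these relations. The group $P$ is one constructed by P.~M.~Neumann \cite{Neu}, and it brings
relations of its own. But moving across an edge rewrites each of them in terms of shorter ones,
so they too become redundant. The principle that self-similarity can absorb infinitely many
relations goes back to Grigorchuk \cite{Gri}, R\"over \cite{Rov} and Nekrashevych \cite{Nek}.
Grigorchuk's group is amenable, and the groups of R\"over and Nekrashevych are $C^*$-simple
\cite{LBMB}. What is new here is a construction in which the principle applies and the ideal
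survives, without any amenable normal subgroup appearing.

The method of \cite{BCFS} turns out to be universal for groups. If $\Gamma$ is not
$C^*$-simple, then some nonzero element of $\ZZ\Gamma$ is annihilated by an orbit
representation with amenable stabiliser. This gives a characterisation of $C^*$-simplicity in
terms of permutation modules over an arbitrary field (see Theorem~\ref{thm:alg}). We have not
seen it elsewhere. The closest result is Kennedy's characterisation by conjugates of amenable
subgroups \cite{Ken}, which gives the easier implication. Kernels of permutation
representations were studied for locally finite groups by Hartley and Zalesski\u{\i}
\cite{HZ}, and in connection with non-Hausdorff groupoids by Hume \cite{Hum1, Hum2}.

Section~\ref{sec:prelim} fixes notation and records the criterion for non-simplicity that we
use. In Section~\ref{sec:neumann} we describe Neumann's group, with proofs of everything
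we need except its amenability. We construct our groups and prove the main theorem in
Section~\ref{sec:amalgam}. Section~\ref{sec:Cstar}, which is independent of the construction,
contains the characterisation of $C^*$-simplicity. We close with examples that mark the limits
of the two theorems.

\section{Preliminaries}\label{sec:prelim}

If $L$ is a group and $Q$ is a group of permutations of a finite set $Y$, then $L \wr Q$
denotes $L^Y \rtimes Q$. We write $\iota_y : L \to L^Y$ for the inclusion of the $y$th
coordinate, so that $q\,\iota_y(l)\,q^{-1} = \iota_{q(y)}(l)$. Commutators are
$[a,b] = aba^{-1}b^{-1}$.

Deleting an edge from a tree leaves two components. We call their vertex sets
\emph{half-trees}, and say that the edge \emph{bounds} them. The complement of a half-tree $h$
is a half-tree $\bar h$. The \emph{root} of $h$ is its vertex on the bounding edge. The
\emph{children} of $h$ are the half-trees contained in $h$ that are bounded by the other edges
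at the root.

\begin{dfn}
A group is of \emph{type $F_n$} if it has a classifying CW-complex with finite $n$-skeleton.
It is of \emph{type $F_\infty$} if it has one with finitely many cells in each dimension.
\end{dfn}

Type $F_2$ is equivalent to finite presentability. Each of these properties passes between a
group and its finite-index subgroups \cite[Section~7.2]{Geo}.

Suppose that $\Gamma$ acts on a set $Z$, and let $u \in Z$. Following
\cite[Proposition~5.2]{BCFS}, we write $[u]$ for the orbit of $u$, and $\pi_{[u]}$ for the
\emph{orbit representation} of $\Gamma$ on $\ell^2([u])$, given by
$\pi_{[u]}(g)\delta_v = \delta_{gv}$.

\begin{lemma}\label{lem:orbit}
Suppose that the stabiliser $\Gamma_u$ is amenable.
\begin{enumerate}
\item\label{it:tempered} The representation $\pi_{[u]}$ extends to $C^*_r(\Gamma)$.
\item\label{it:two elements} Let $g, g'$ be commuting nontrivial elements of $\Gamma$ such
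    that every point of $[u]$ is fixed by at least one of them. Then $(1-g)(1-g')$ generates a
    nonzero proper closed ideal of $C^*_r(\Gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The trivial representation of the amenable group $\Gamma_u$ is weakly contained in its regular
representation. Induction to $\Gamma$ preserves weak containment, and it carries these two
representations to $\pi_{[u]}$ and to the regular representation of $\Gamma$. This
proves~(\ref{it:tempered}).

For~(\ref{it:two elements}), let $f = (1-g)(1-g') = (1-g')(1-g)$. The coefficient of the
identity in $f$ is $1$ or $2$, so $f \neq 0$. For each $v \in [u]$, one of the two
factorisations shows that $\pi_{[u]}(f)\delta_v = 0$. So $f$ is in the kernel of a unital
representation of $C^*_r(\Gamma)$.
\end{proof}

\begin{rmk}
Suppose that $Z$ is a compact, totally disconnected $\Gamma$-space, partitioned into clopen
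sets $U$ and $U'$ which are fixed pointwise by $g$ and $g'$ respectively. Then
$B = \{g\} \times U$ and $B' = \{g'\} \times U'$ are bisections of isotropy in the
transformation groupoid. In its convolution algebra,
\[
f = (1-g')(1_{s(B)} - 1_B) + (1-g)(1_{s(B')} - 1_{B'}).
\]
So $f$ is an element of the group ring that lies in the ideal found in
\cite[Proposition~4.4]{BCFS}.
\end{rmk}

\section{Neumann's group}\label{sec:neumann}

Fix an integer $d \ge 6$. Let $X := \{1, \dots, d\}$ and $A := \Alt(X)$. For $x \in X$, the
stabiliser $A_x \cong \Alt(d-1)$ is a non-abelian simple group. Let $\tP$ be the free product of
the $d$ groups $A_x$. For $a \in A_x$ we write $a_x$ for the copy of $a$ in the $x$th free
factor. We write $\ell(p)$ for the number of syllables in the reduced form of $p \in \tP$.

Since $A_x$ commutes with $\iota_x(\tP)$ in $\tP \wr A$, there is a homomorphism
\[
\tpsi : \tP \to \tP \wr A \quad\text{such that}\quad \tpsi(a_x) = a\,\iota_x(a_x).
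\]
For $p \in \tP$, define $\sigma_p \in A$ and the \emph{sections} $p|_x \in \tP$ by
$\tpsi(p) = \sigma_p \prod_{x \in X} \iota_x(p|_x)$. Then
\begin{equation}\label{eq:sections}
(pq)|_x = p|_{\sigma_q(x)}\; q|_x .
\end{equation}
The recursion $p(xw) := \sigma_p(x)\, p|_x(w)$ defines an action of $\tP$ on the rooted tree
$X^*$ of finite words. Let $K$ be the kernel of this action, and let $P := \tP/K$. Sections of
elements of $P$ are defined in the same way.

The group $P$ and the isomorphism in the next lemma are due to Neumann \cite{Neu}. We need to
know that the surjectivity holds already for $\tP$, so we give the argument.

\begin{lemma}\label{lem:neumann}
With notation as above:
\begin{enumerate}
\item\label{it:onto} $\tpsi$ is surjective, $\tpsi(K) = K^X$, and $\tpsi$ induces an
    isomorphism $\psi : P \to P \wr A$;
\item\label{it:contract} if $k \in K \setminus \{1\}$, then
    $\tpsi(k) = \prod_{x} \iota_x(k|_x)$, where $k|_x \in K$ and $\ell(k|_x) < \ell(k)$ for
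    every $x \in X$;
\item\label{it:free} $K$ is a free group; and
\item\label{it:amenable} $P$ is nontrivial, perfect and amenable.
\end{enumerate}
\end{lemma}
\begin{proof}
(\ref{it:onto}) Fix $x \in X$. Let $y, z \in X \setminus \{x\}$ be distinct, let
$a \in A_x \cap A_y$, and let $b \in A_x \cap A_z$. Then
\[
\tpsi(a_x a_y^{-1}) = \iota_x(a_x)\,\iota_y(a_y^{-1})
\quad\text{and}\quad
\tpsi(b_x b_z^{-1}) = \iota_x(b_x)\,\iota_z(b_z^{-1}).
\]
The commutator of these two elements is $\iota_x([a,b]_x)$. As $y,z,a,b$ vary, the elements
$[a,b]$ form a conjugation-invariant subset of $A_x$. This subset contains a nontrivial element:
take $a = (z\ u\ v)$ and $b = (y\ u\ v)$ with $x,y,z,u,v$ distinct. So it generates the simple
group $A_x$.

Hence the image of $\tpsi$ contains $\iota_x(c_x)$ for all $c \in A_x$. It therefore contains
$c = \tpsi(c_x)\,\iota_x(c_x)^{-1}$. The groups $A_x$ generate $A$, so the image contains $A$.
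Conjugating by $A$ shows that it contains $\iota_y(c_x)$ for all $x, y \in X$ and $c \in A_x$.
Thus $\tpsi$ is surjective. By definition of the action on $X^*$ we have
$K = \tpsi^{-1}(K^X)$, and the other two assertions follow.

(\ref{it:contract}) Only the inequality needs proof. An element of length $1$ acts
nontrivially on $X$, so $n := \ell(k) \ge 2$. Write $k = s_n \cdots s_1$ in reduced form. Put
$x_0 := x$ and $x_i := \sigma_{s_i}(x_{i-1})$. By~\eqref{eq:sections},
\[
k|_x = s_n|_{x_{n-1}} \cdots s_2|_{x_1}\; s_1|_{x_0}.
\]
The term $s_i|_{x_{i-1}}$ equals $s_i$ if $s_i$ belongs to the free factor indexed by
$x_{i-1}$, and is trivial otherwise. In the first case $x_i = x_{i-1}$. As $s_{i+1}$ belongs to
a different free factor, the next term is then trivial. So no two consecutive terms are
nontrivial, and $\ell(k|_x) \le \lceil n/2 \rceil < n$.

(\ref{it:free}) The normal subgroup $K$ meets each free factor trivially, so it is free by the
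Kurosh subgroup theorem.

(\ref{it:amenable}) The group $P$ is generated by perfect subgroups and acts nontrivially on
$X$. An automorphism of $X^*$ is called \emph{finite-state} if it has finitely many distinct
iterated sections. It is called \emph{bounded} if the number of words of length $n$ at which its
iterated section is nontrivial is bounded independently of $n$. Bartholdi, Kaimanovich and
Nekrashevych proved that the group of all bounded finite-state automorphisms of $X^*$ is
amenable \cite{BKN}. The iterated section of $a_x$ is $a_x$ at each word $x^n$ and is trivial
at every other word. So $P$ is a subgroup of this amenable group.
\end{proof}

\section{Finitely presented simple groups}\label{sec:amalgam}

We keep the notation of Section~\ref{sec:neumann}. Let $\Omega := \{0\} \cup X$ and
$E := \Alt(\Omega)$, and identify $A$ with the stabiliser of $0$ in $E$. Put
\[
W := P \wr E = P^\Omega \rtimes E .
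\]
The subgroup $P^\Omega \rtimes A = \iota_0(P) \times (P \wr A)$ has index $d+1$ in $W$. By
Lemma~\ref{lem:neumann}(\ref{it:onto}), the map $(p,q) \mapsto \iota_0(p)\psi(q)$ is an
isomorphism of $C := P \times P$ onto this subgroup.

Take two copies $W^+$ and $W^-$ of $W$. For $w \in W$ and a sign $\eps$, write $w^\eps$ for the
copy of $w$ in $W^\eps$. We amalgamate the two copies along $C$, exchanging its factors:
\begin{equation}\label{eq:Gamma}
\Gamma_d := W^+ *_C W^-
  = \big\langle W^+, W^- \;\big|\; \iota_0(p)^{\eps} = \psi(p)^{-\eps}
     \text{ for } p \in P \text{ and } \eps = \pm \big\rangle .
\end{equation}
Here and below, a superscript $-\eps$ denotes the opposite copy and not an inverse.

\begin{theorem}\label{thm:main}
For every $d \ge 6$, the group $\Gamma_d$ is simple, non-amenable and of type $F_3$, and in
particular is finitely presented. Its reduced $C^*$-algebra is not simple.
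\end{theorem}

We write $\Gamma$ for $\Gamma_d$ during the proof. The first step is to understand the action
of $\Gamma$ on the Bass--Serre tree $T$ of~\eqref{eq:Gamma} (see \cite{Ser}). This tree is
$(d+1)$-regular, and $\Gamma$ acts transitively on its edges without inversions. There is an
edge with stabiliser $C$ whose endpoints $v^+$ and $v^-$ have stabilisers $W^+$ and $W^-$.

The edges at $v^\eps$ are indexed by $\Omega$, with $0$ corresponding to the edge joining $v^+$
to $v^-$. The group $W^\eps$ permutes them through its quotient $E$. Let $h^\eps_\omega$ be the
half-tree that is bounded by the edge $\omega$ at $v^\eps$ and does not contain $v^\eps$. The
stabiliser of $h^\eps_0$ is $C$, which normalises $\iota_0(P)^\eps$. So we may define a subgroup
$P_h$ of $\Gamma$ for each half-tree $h$ by
\[
P_h := g\,\iota_0(P)^\eps g^{-1} \quad\text{whenever } h = g h^\eps_0 .
\]
Then $gP_hg^{-1} = P_{gh}$ for all $g \in \Gamma$, and $P_{h^\eps_\omega} = \iota_\omega(P)^\eps$.
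The stabiliser of the edge bounding $h$ is $P_h \times P_{\bar h}$.

\begin{lemma}\label{lem:tree}
If $h \subseteq h'$ are half-trees, then $P_h \subseteq P_{h'}$. The group $P_h$ fixes $\bar h$
pointwise. The action of $\Gamma$ on $T$ is faithful.
\end{lemma}
\begin{proof}
The children of $h^\eps_0$ are the half-trees $h^{-\eps}_x$ with $x \in X$. By~\eqref{eq:Gamma},
\begin{equation}\label{eq:children}
P_{h^\eps_0} = \psi(P)^{-\eps} = (P \wr A)^{-\eps} \supseteq \iota_x(P)^{-\eps}
  = P_{h^{-\eps}_x}.
\end{equation}
So the first assertion holds when $h$ is a child of $h'$, and in general by induction.

Each edge with an endpoint in $\bar h$ bounds a half-tree $h'$ containing $h$. That edge is
fixed by $P_{h'}$, and hence by $P_h$. This proves the second assertion.

Let $L$ be the set of $p \in P$ for which $\iota_0(p)^+$ or $\iota_0(p)^-$ acts trivially on
$T$. Suppose that $\iota_0(p)^\eps = \psi(p)^{-\eps}$ acts trivially. It fixes the edges at
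$v^{-\eps}$, so $\sigma_p = 1$, and it is the product of the elements $\iota_x(p|_x)^{-\eps}$.
These are supported on disjoint half-trees, so each of them acts trivially. Since
$\iota_x(p|_x)^{-\eps}$ is conjugate to $\iota_0(p|_x)^{-\eps}$, we obtain $p|_x \in L$. Thus
each element of $L$ fixes $X$ pointwise and has all of its sections in $L$. It follows that $L$
acts trivially on $X^*$, so $L = \{1\}$.

So each $P_h$ acts faithfully. The kernel of the action of $\Gamma$ is contained in
$P_h \times P_{\bar h}$, and the two factors have disjoint supports. Hence the kernel is trivial.
\end{proof}

Simplicity now follows from a standard commutator argument, as in \cite{Tit}.

\begin{prop}\label{prp:simple}
The group $\Gamma$ is simple.
\end{prop}
\begin{proof}
Let $N$ be a normal subgroup of $\Gamma$ containing an element $n \neq 1$. By
Lemma~\ref{lem:tree}, $n$ acts nontrivially on $T$, so it moves an end of $T$. Hence there is a
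half-tree $h$ with $nh \cap h = \emptyset$. Then $P_{nh} \subseteq P_{\bar h}$ commutes with
$P_h$. For $g, g' \in P_h$ we have $[g,n] \in gP_{nh}$, so
\[
[g,g'] = [[g,n],g'] \in N .
\]
Since $P$ is perfect, $P_h \subseteq N$.

There are two $\Gamma$-orbits of half-trees, and $h$ and its children lie in different ones. So
Lemma~\ref{lem:tree} implies that $N$ contains $P_{h'}$ for every half-tree $h'$.
By~\eqref{eq:children}, it contains $(P \wr A)^+$ and $(P \wr A)^-$. The conjugates of
$P \wr A$ in $W$ generate $W$, so $N = \Gamma$.
\end{proof}

To obtain a finite presentation, we replace $P$ by $\tP$ in~\eqref{eq:Gamma} and show that the
group does not change. Let $\tW := \tP \wr E$ and $\tC := \tP \times \tP$. Since $\tP$ is a
finite free product of finite groups, it has a finitely generated free subgroup of finite index.
So $\tW$ and $\tC$ have finite-index subgroups that are finite products of finitely generated
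free groups. In particular, both are of type $F_\infty$.

\begin{prop}\label{prp:fp}
Let $\tG$ be the quotient of $\tW^+ * \tW^-$ by the finitely many relations
\begin{equation}\label{eq:relations}
\iota_0(a_x)^\eps = \big(a\,\iota_x(a_x)\big)^{-\eps}
\qquad (x \in X,\ a \in A_x,\ \eps = \pm).
\end{equation}
Then the natural map $\tG \to \Gamma$ is an isomorphism. In particular, $\Gamma$ is finitely
presented.
\end{prop}
\begin{proof}
The elements $a_x$ generate $\tP$, and $\iota_0$ and $\tpsi$ are homomorphisms. So
$\iota_0(p)^\eps = \tpsi(p)^{-\eps}$ holds in $\tG$ for all $p \in \tP$. The kernel of
$\tW \to W$ is $K^\Omega$, which is the normal closure of $\iota_0(K)$. Comparing
with~\eqref{eq:Gamma}, we see that $\Gamma$ is obtained from $\tG$ by killing $\iota_0(K)^+$ and
$\iota_0(K)^-$.

We show by induction on $\ell(k)$ that $\iota_0(k)^+$ and $\iota_0(k)^-$ are already trivial in
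$\tG$ for each $k \in K$. This is clear if $k = 1$. If $k \neq 1$, then in $\tG$ we have
\[
\iota_0(k)^\eps = \tpsi(k)^{-\eps} = \prod_{x \in X} \iota_x(k|_x)^{-\eps}.
\]
The $x$th factor is conjugate to $\iota_0(k|_x)^{-\eps}$. By
Lemma~\ref{lem:neumann}(\ref{it:contract}), $k|_x$ belongs to $K$ and is shorter than $k$. So
every factor is trivial by the inductive hypothesis.
\end{proof}

The same induction works one dimension higher. If $u$ and $v$ are commuting elements of a group
$L$, we write $u \wedge v \in H_2(L)$ for the image of the standard generator of $H_2(\ZZ^2)$
under $(i,j) \mapsto u^iv^j$. This class is natural in $L$, and $u \mapsto u \wedge v$ is a
homomorphism on the centraliser of $v$. All homology has integer coefficients.

\begin{prop}\label{prp:F3}
The group $\Gamma$ is of type $F_3$.
\end{prop}
\begin{proof}
For $p \in \tP$, write $p_+ := (p,1)$ and $p_- := (1,p)$ for the corresponding elements of
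$\tC$. Define homomorphisms $\alpha^\eps : \tC \to \tW^\eps$ by
\[
\alpha^\eps(p_\eps) := \iota_0(p)^\eps
\quad\text{and}\quad
\alpha^\eps(p_{-\eps}) := \tpsi(p)^\eps .
\]
Choose classifying complexes for $\tC$, $\tW^+$ and $\tW^-$ with finitely many cells in each
dimension, and choose cellular maps inducing $\alpha^+$ and $\alpha^-$. Let $Y$ be the double
mapping cylinder of these maps. It has finitely many cells in each dimension. By van Kampen's
theorem and Proposition~\ref{prp:fp}, $\pi_1(Y) = \Gamma$.

It suffices to prove that the universal cover $\tY$ satisfies $H_2(\tY) = 0$. For then
$\pi_2(Y) = 0$ by the Hurewicz theorem, and attaching cells of dimension at least $4$ to $Y$
yields a classifying complex for $\Gamma$.

The map $\tW^\eps \to \Gamma$ has image $W^\eps$ and kernel $K^\Omega$. The map $\tC \to \Gamma$
has image $C$ and kernel $K \times K$. So the Mayer--Vietoris sequence for $\tY$ contains an
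exact sequence of $\ZZ\Gamma$-modules
\[
M_2 \xrightarrow{\ \partial_2\ } M'_2 \longrightarrow H_2(\tY) \longrightarrow
M_1 \xrightarrow{\ \partial_1\ } M'_1,
\]
in which $\partial_j = \alpha^+_* - \alpha^-_*$,
\[
M_j := \ZZ\Gamma \otimes_{\ZZ C} H_j(K \times K),
\quad\text{and}\quad
M'_j := \bigoplus_{\eps = \pm} \ZZ\Gamma \otimes_{\ZZ W^\eps} H_j(K^\Omega).
\]
We show that $\partial_1$ is injective and that $\partial_2$ is surjective.

The two factors of $K \times K$ give a decomposition $M_1 = M_1^+ \oplus M_1^-$. The summand
$M_1^\eps$ is generated as a module by the elements $1 \otimes k_\eps$ with $k \in K$. Define
module maps $\Phi, \Psi : M_1 \to M'_1$ by letting $\Phi$ be $\alpha^\eps_*$ on $M^\eps_1$ and
letting $\Psi$ be $\alpha^{-\eps}_*$ on $M_1^\eps$. Then $\partial_1$ agrees with $\Phi - \Psi$
on $M_1^+$, and with its negative on $M_1^-$.

The $W^\eps$-module $H_1(K^\Omega) = \bigoplus_{\omega} H_1(\iota_\omega(K))$ is induced from
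the $C$-module $H_1(\iota_0(K))$. So $\Phi$ is an isomorphism. For each $x \in X$, choose
$e_x \in E$ with $e_x(0) = x$. Then $D := \Phi^{-1}\Psi$ satisfies
\[
D(1 \otimes k_\eps) = \sum_{x \in X} (e_x)^{-\eps} \otimes (k|_x)_{-\eps}.
\]
By Lemma~\ref{lem:neumann}(\ref{it:contract}), each generator $1 \otimes k_\eps$ is annihilated
by a power of $D$. Since $D$ is $\ZZ\Gamma$-linear, the same is true of each element of $M_1$.
So $1 - D$ is injective, and hence so is $\partial_1$.

Now consider $\partial_2$. Since $K$ is free, the K\"unneth formula shows that $M'_2$ is
generated as a module by the elements
\begin{equation}\label{eq:tori}
\big(\iota_\omega(k) \wedge \iota_{\omega'}(l)\big)^\eps
\qquad (k, l \in K,\ \omega \neq \omega' \in \Omega,\ \eps = \pm).
\end{equation}
We prove by induction on $\ell(k)$ that all of these lie in the image of $\partial_2$. If
$k = 1$ they are zero, so suppose that $k \neq 1$. Translating by an element of $E^\eps$, we may
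assume that $\omega = 0$, so that $\omega' \in X$. By Lemma~\ref{lem:neumann}(\ref{it:onto}),
there exists $m \in K$ such that $\tpsi(m) = \iota_{\omega'}(l)$. Up to sign, $\partial_2$
carries $1 \otimes (k_\eps \wedge m_{-\eps})$ to
\begin{multline*}
\big(\iota_0(k) \wedge \tpsi(m)\big)^\eps - \big(\tpsi(k) \wedge \iota_0(m)\big)^{-\eps} \\
 = \big(\iota_0(k) \wedge \iota_{\omega'}(l)\big)^\eps
   - \sum_{x \in X} \big(\iota_x(k|_x) \wedge \iota_0(m)\big)^{-\eps}.
\end{multline*}
Each term of the last sum has the form~\eqref{eq:tori} with $k$ replaced by a shorter element of
$K$. So it is in the image of $\partial_2$, and this completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions \ref{prp:simple}~and~\ref{prp:F3} show that $\Gamma$ is simple and of type $F_3$.
It is an amalgam over a subgroup of index $d+1 \ge 3$ in each factor. So it contains a
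non-abelian free group and is not amenable.

Let $u$ be an end of $T$, represented by a ray $(v_n)$. For each $g \in \Gamma_u$ there is an
integer $\beta(g)$ such that $gv_n = v_{n + \beta(g)}$ for all large $n$. The map
$\beta : \Gamma_u \to \ZZ$ is a homomorphism, and its kernel is the increasing union of the
pointwise stabilisers of the subrays of $(v_n)$. Each of these embeds in $W$, which is amenable
by Lemma~\ref{lem:neumann}(\ref{it:amenable}). So $\Gamma_u$ is amenable.

Fix a half-tree $h$ and nontrivial elements $g \in P_h$ and $g' \in P_{\bar h}$. They commute.
Every ray in $T$ eventually lies in $h$ or in $\bar h$, so Lemma~\ref{lem:tree} implies that
every end is fixed by $g'$ or by $g$. By Lemma~\ref{lem:orbit}(\ref{it:two elements}),
$C^*_r(\Gamma)$ is not simple.
\end{proof}

\begin{rmk}
Once Lemma~\ref{lem:tree} is known, the last two paragraphs of this proof are an instance of
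\cite[Theorem~A]{LB}. We included them because they exhibit an explicit element of the ideal.
\end{rmk}

\begin{cor}\label{cor:main}
The groups $\Gamma_d$ are pairwise non-isomorphic. Each has trivial amenable radical, and each
$C^*_r(\Gamma_d)$ has a unique tracial state. No $\Gamma_d$ is a limit of $C^*$-simple groups in
the space of marked groups.
\end{cor}
\begin{proof}
A finite non-abelian simple subgroup $S$ of $\Gamma_d$ fixes a vertex of $T$. As $S$ acts
faithfully on $T$, there is a vertex fixed by $S$ at which it permutes the edges nontrivially.
So $S$ embeds in $\Alt(d+1)$. Since $E^+ \cong \Alt(d+1)$, the group $\Gamma_d$ determines $d$.

A non-amenable simple group has trivial amenable radical, and the trace is then unique by
\cite[Theorem~1.3]{BKKO}. Finitely presented simple groups are isolated points in the space of
marked groups \cite{CGP}, and this gives the last assertion.
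\end{proof}

\section{Simplicity of reduced group \texorpdfstring{$C^*$}{C*}-algebras}\label{sec:Cstar}

In this section $\Gamma$ is an arbitrary discrete group. We show that an element of the group
ring can always play the part that $(1-g)(1-g')$ played above.

\begin{theorem}\label{thm:alg}
Let $\Gamma$ be a discrete group and let $\kk$ be a field. The following are equivalent:
\begin{enumerate}
\item\label{it:Cstar simple} $C^*_r(\Gamma)$ is simple;
\item\label{it:faithful} for every amenable subgroup $H$ of $\Gamma$, the permutation module
    $\kk[\Gamma/H]$ is a faithful $\kk\Gamma$-module; and
\item\label{it:full} every nonzero element of $\ZZ\Gamma$ generates $C^*_r(\Gamma)$ as a closed
    ideal.
\end{enumerate}
\end{theorem}

The proof uses the Furstenberg boundary $Z$ of $\Gamma$. This is a compact Hausdorff
$\Gamma$-space. We need the following facts about it, from \cite{KK} and
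\cite[Sections 2~and~3]{BKKO}.
\begin{itemize}
\item The weak$^*$-closure of each orbit in $\Prob(Z)$ contains every point mass.
\item The stabiliser of each point of $Z$ is amenable.
\item The fixed-point set $\Fix(s)$ of each $s \in \Gamma$ is clopen in $Z$.
\item $\Gamma$ is $C^*$-simple if and only if it acts freely on $Z$.
\end{itemize}
We first show that if the action is not free, then a single stabiliser contains enough elements
to fix most of the mass of every measure.

\begin{lemma}\label{lem:cover}
Suppose that $\Gamma$ is not $C^*$-simple, and fix $u \in Z$. There is a finite set
$S \subseteq \Gamma_u \setminus \{1\}$ such that for every $\mu \in \Prob(Z)$ there exists
$t \in S$ with $\mu(\Fix(t)) > 3/4$.
\end{lemma}
\begin{proof}
Choose $s \neq 1$ such that the clopen set $U := \Fix(s)$ is nonempty. Given
$\mu \in \Prob(Z)$, let $\nu := (\mu + \delta_u)/2$. The orbit closure of $\nu$ contains a point
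mass in $U$, so there exists $g \in \Gamma$ with $\nu(g^{-1}U) > 7/8$. This forces
$u \in g^{-1}U$ and $\mu(g^{-1}U) > 3/4$. So $t := g^{-1}sg$ belongs to
$\Gamma_u \setminus \{1\}$ and satisfies $\mu(\Fix(t)) > 3/4$.

Thus the open sets $\{\mu : \mu(\Fix(t)) > 3/4\}$, for $t \in \Gamma_u \setminus \{1\}$, cover
the compact space $\Prob(Z)$. A finite subcover gives $S$.
\end{proof}

\begin{prop}\label{prp:kernel}
Suppose that $\Gamma$ is not $C^*$-simple, and fix $u \in Z$. For every field $\kk$, there is a
nonzero $f \in \kk\Gamma_u$ that acts as zero on the permutation module with basis $[u]$.
\end{prop}
\begin{proof}
Let $S$ be as in Lemma~\ref{lem:cover}. Since $\Gamma_u$ is amenable, it has a nonempty finite
subset $F$ such that $|\{a \in F : ta \notin F\}| \le |F|/2$ for all $t \in S$. For $t \in S$, let
\[
V_t := \{\phi \in \kk^F : \phi(ta) = \phi(a) \text{ whenever } a, ta \in F\}.
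\]
The dimension of $V_t$ is the number of components of the graph on $F$ in which $a$ is joined to
$ta$. Since $t \neq 1$, an isolated vertex $a$ of this graph satisfies $ta \notin F$. So at most
half of the vertices are isolated, and hence
\begin{equation}\label{eq:dimension}
\dim V_t \le 3|F|/4 .
\end{equation}

For $v, w \in [u]$, let $\phi_{w,v} \in \kk^F$ be the characteristic function of
$\{a \in F : av = w\}$. If $t \in S$ fixes $w$, then $\phi_{w,v} \in V_t$. We claim that the
functions $\phi_{w,v}$ do not span $\kk^F$. If they do, then there is a basis
$\{\phi_{w_j,v_j} : 1 \le j \le |F|\}$ of $\kk^F$ consisting of such functions. Apply
Lemma~\ref{lem:cover} to $\mu := |F|^{-1}\sum_j \delta_{w_j}$. We obtain $t \in S$ that fixes
$w_j$ for more than $3|F|/4$ values of $j$. The corresponding basis elements lie in $V_t$, which
contradicts~\eqref{eq:dimension}. This proves the claim.

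So there is a nonzero $f = \sum_{a \in F} f(a)\,a$ such that
$\sum_{a \in F} f(a)\phi_{w,v}(a) = 0$ for all $v,w \in [u]$. This sum is the coefficient of $w$
in $f \cdot v$. Hence $f$ acts as zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Proposition~\ref{prp:kernel} gives \mbox{$(\ref{it:faithful})\implies(\ref{it:Cstar simple})$},
because $\Gamma_u$ is amenable. The implication
\mbox{$(\ref{it:Cstar simple})\implies(\ref{it:full})$} is trivial.

For \mbox{$(\ref{it:full})\implies(\ref{it:Cstar simple})$}, suppose that $\Gamma$ is not
$C^*$-simple. Apply Proposition~\ref{prp:kernel} over $\QQ$ and clear denominators. This gives a
nonzero $f \in \ZZ\Gamma$ with $\pi_{[u]}(f) = 0$. By Lemma~\ref{lem:orbit}(\ref{it:tempered}),
$f$ generates a proper closed ideal of $C^*_r(\Gamma)$.

The implication \mbox{$(\ref{it:Cstar simple})\implies(\ref{it:faithful})$} is essentially in
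\cite{Ken}. Let $H$ be amenable, and let $f \in \kk\Gamma$ be nonzero with support $F$. There is
an $H$-invariant $\mu \in \Prob(Z)$, and there is a net $(g_i)$ in $\Gamma$ such that $g_i\mu$
converges to a point mass $\delta_z$. An element of $\Gamma$ that lies in $g_iHg_i^{-1}$ for a
cofinal set of $i$ fixes $z$, and so is trivial because the action is free. Hence
$F^{-1}F \cap g_iHg_i^{-1} = \{1\}$ for some $i$. The cosets $ag_iH$ with $a \in F$ are then
distinct, so $f \cdot g_iH \neq 0$.
\end{proof}

\begin{cor}
Let $\Gamma$ be a non-amenable group. Suppose that, for some field $\kk$, the augmentation ideal
is the only nonzero proper ideal of $\kk\Gamma$. Then $\Gamma$ is $C^*$-simple.
\end{cor}
\begin{proof}
An amenable subgroup $H$ is proper, so $\Gamma$ acts nontrivially on $\Gamma/H$. Hence the
annihilator of $\kk[\Gamma/H]$ does not contain the augmentation ideal, and must be zero. Now
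apply Theorem~\ref{thm:alg}.
\end{proof}

\section{Examples}\label{sec:examples}

We first indicate where the choice of Neumann's group matters, and then show that two natural
strengthenings of Theorem~\ref{thm:alg} fail.

\begin{example}[Finitary automorphisms]
Let $P_0$ be the union of the finite iterated wreath products $A \wr \dots \wr A$, acting on
$X^*$. Then $P_0 \cong P_0 \wr A$, and $P_0$ is perfect and locally finite. So we can use it in
place of $P$ in~\eqref{eq:Gamma}. Lemma~\ref{lem:tree}, Proposition~\ref{prp:simple} and the
argument for non-simplicity of the reduced $C^*$-algebra are unchanged. The result is a group of
the kind constructed in \cite{LB}. But $P_0$ is not finitely generated, so there is no analogue
of the finite list~\eqref{eq:relations}. In Neumann's group, each generator $a_x$ acts
nontrivially at every vertex of an infinite ray. This is what allows finitely many generators to
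reach all levels of the tree.
\end{example}

\begin{example}[Amenability]
The word ``amenable'' cannot be dropped from Theorem~\ref{thm:alg}(\ref{it:faithful}). A
non-abelian free group $\Gamma$ is $C^*$-simple \cite{Pow}. But if $H$ is its commutator
subgroup, then $1 - g$ annihilates $\kk[\Gamma/H]$ for every $g \in H$.
\end{example}

\begin{example}[Other ideals]
Theorem~\ref{thm:alg} provides one proper ideal that meets the group ring, and it is not true
that every nonzero ideal does so. In $C^*_r(\ZZ) \cong C(\TT)$, the functions vanishing on a
proper closed arc of positive length form a nonzero ideal that contains no nonzero Laurent
polynomial.
\end{example}

The groups $\Gamma_d$ have torsion, and our argument gives no finiteness property beyond $F_3$.
We do not know whether a group with trivial amenable radical that is not $C^*$-simple can be of
type $F_\infty$, or can be both finitely presented and torsion-free.

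\end{document}
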